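# F-isocrystals, cohomology jumps in rank two, and maps of varieties to curves in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a rank two $\ell$-adic local system with geometric monodromy dense in $SL_2$ on a smooth variety over a finite field. It is shown that $L$ comes from a curve if and only if infinitely many of its symmetric powers have nonzero first cohomology of weight one. The criterion is effective, with a sharp bound in terms of the $p$-adic slopes of $L$. As a corollary, an ordinary $L$ is either cohomologically rigid or comes from a curve. This is a characteristic $p$ form of the dichotomy of Simpson and Corlette–Simpson. The map to a curve is obtained from a $p$-adic first integral of the foliation defined by the slope filtration of the crystalline companion of $L$.

---

Let $X$ be a smooth geometrically connected variety over a finite field $\mathbb F_q$ of characteristic $p$, and put $\bar X=X\otimes\bar{\mathbb F}_q$. We do not assume that $X$ is proper, or that it lifts to characteristic zero. A local system will mean a lisse $\bar{\mathbb Q}_\ell$-sheaf, with $\ell\ne p$. Throughout, $L$ is a rank two local system on $X$ with trivial determinant, whose monodromy on $\bar X$ is Zariski dense in $SL_2$.

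Say that $L$ *comes from a curve* if there are a nonconstant morphism $f:\bar X\to C$ to a smooth projective curve, with irreducible general fiber, and a dense open set $C^\circ\subseteq C$, such that over $f^{-1}(C^\circ)$ the sheaf $\operatorname{ad}L=\operatorname{Sym}^2L$ is the pullback of a local system on $C^\circ$. We will show that this property can be read off from first cohomology.

Over $\mathbb C$, results of this kind are proved analytically. In rank one, Green and Lazarsfeld [GL], Beauville [B] and Arapura [A] showed that positive-dimensional families of characters with nonzero $H^1$ are explained by maps to curves. In rank two, Simpson [S] and Corlette and Simpson [CS] showed that a Zariski dense local system is either rigid or factors through an orbifold curve. Their argument rests on harmonic maps to trees [GS]. This tool is unavailable in characteristic $p$, where all $\ell$-adic representations have compact image. There, Esnault and Kerz [EK] have proved the linearity of rank one jump loci, and Krishnamoorthy and Pál [KP] have studied the other half of [CS], which relates rank two local systems to abelian schemes. I know of no earlier result that produces a map to a curve from the cohomology of a rank two local system in characteristic $p$.

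Call a local system $N$ on $X$ *normalized* if it is a direct sum of irreducible local systems with determinants of finite order. This class contains $L$ and is closed under tensor operations. By work of Lafforgue and Deligne (see [K3, Theorem 0.1.1]), such an $N$ is pure of weight zero, its Frobenius polynomials have coefficients in a number field, and their roots are units away from $p$. For a valuation $v$ above $p$ on $\bar{\mathbb Q}\subset\bar{\mathbb Q}_\ell$, scaled so that $v(q)=1$, set
$$s_v(N)=\max\ |v(\beta)|/\deg x ,$$
where $x$ runs over the closed points of $X$ and $\beta$ over the eigenvalues of Frobenius on $N_x$. One has $0\le s_v(L)\le 1/2$ [DK]. We call $L$ *ordinary* if $s_v(L)=1/2$ for some $v$.

Write $IH^1(N)$ for the part of weight one of $H^1(\bar X,N)$. It is all of $H^1$ when $X$ is proper, and it does not change when $X$ is replaced by a dense open subset. The vanishing of $IH^1(\operatorname{ad}L)$ is cohomological rigidity in the sense of [EG].

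**Theorem 1.** *Let $N$ be normalized, and suppose that*
$$(m+2)\,s_v(L)>s_v(N)+\tfrac32$$
*for some $v$. If $IH^1(\operatorname{Sym}^mL\otimes N)\neq0$, then $L$ comes from a curve.*

**Corollary.** *The following are equivalent.*

(a) *$L$ comes from a curve.*

(b) *$IH^1(\operatorname{Sym}^mL)\ne0$ for all large even $m$.*

(c) *$IH^1(\operatorname{Sym}^mL)\ne0$ for infinitely many $m$.*

*Proof.* For (c)⇒(a), it suffices to find $v$ with $s_v(L)>0$. If there were none, Kronecker's theorem would make all Frobenius eigenvalues roots of unity, of bounded order. By Chebotarev's theorem, the trace would then take finitely many values on the monodromy group, which is impossible.

For (a)⇒(b), write $\operatorname{Sym}^mL=f^*W_m$ over $j:C^\circ\hookrightarrow C$, for $m$ even. Then $H^1(C,j_*W_m)$ injects into $IH^1(\operatorname{Sym}^mL)$. Each inertia group has finite or unipotent image in $PGL_2$. Take the covering of $C$ defined by a torsion-free normal open subgroup of the projective monodromy group. Let $d$ be its degree, and let $C'$ be obtained from it by removing the points with infinite local monodromy. Then $\chi(C')<0$, since $C'$ carries a tame local system with dense monodromy. The character of $\operatorname{Sym}^m$ is bounded in $m$ at each nontrivial element of finite order in $PGL_2$. Hence the Grothendieck–Ogg–Shafarevich and Hurwitz formulas give $\chi(C,j_*W_m)=(m+1)\chi(C')/d+O(1)$, which is negative for large $m$. ∎

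Taking $N$ trivial in Theorem 1 also gives the following.

**Corollary.** *Suppose that $L$ is ordinary, or more generally that $s_v(L)>3/8$ for some $v$. Then either $L$ comes from a curve, or $IH^1(\operatorname{Sym}^mL)=0$ for all $m\ge2$. In the second case $L$ is cohomologically rigid.*

The inequality in Theorem 1 cannot be weakened to allow equality. Let $X\to S$ be the universal abelian surface over a component of the ordinary locus of a Hilbert modular surface. Let $L$ be the pullback to $X$ of a rank two summand of the relative $H^1$, twisted to have trivial determinant. Then $s_v(L)=1/2$, and the Leray sequence gives $IH^1(L)\ne0$. If $L$ came from a curve, $S$ would be covered by curves along which the abelian surface is isogenous to a constant one, and the ordinary locus contains no such curves. For each $m\ge1$, the choice $N=\operatorname{Sym}^{m-1}L$ gives equality in the bound, while $\operatorname{Sym}^mL\otimes N$ contains $L$.

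The next theorem applies to deformations with arbitrary slopes. Let $L'$ be a normalized rank two local system with trivial determinant. Call $L'$ a *deformation* of $L$ if there exist

- a finite extension $\Lambda$ of $\mathbb Q_\ell$, with integers $\mathcal O$, over which both are defined;
- a complete noetherian local $\mathcal O$-algebra $R$ that is a domain, and a continuous representation $P:\pi_1(\bar X)\to SL_2(R)$;
- $\mathcal O$-algebra maps $x,x':R\to\mathcal O$ carrying $P$ to the geometric monodromy of $L$ and of $L'$.

**Theorem 2.** *Let $X$ be projective. If $L$ has a deformation $L'$ with $s_v(L')<s_v(L)$ for some $v$, then $L$ comes from a curve. In particular, this holds if $L$ deforms to a local system with finite monodromy.*

These results fall short of the full Corlette–Simpson dichotomy. On a projective $X$, a nonrigid $L$ that does not come from a curve would have $s_v(L)\le3/8$ for every $v$, and would minimize every $s_v$ among its deformations. I have not been able to exclude this case.

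The proof of Theorem 1 takes place on the $p$-adic side, and uses four known facts.

(A) A normalized local system has a *companion* at $v$. This is an overconvergent $F$-isocrystal with the same Frobenius polynomials (Abe [Ab] for curves, Kedlaya [K3, Theorem 0.1.1] in general).

(B) On a smooth connected variety over a finite field, a local system pure of weight zero and its companion have $H^0$ of the same dimension, and the same Frobenius eigenvalues of weight one on $H^1$. Indeed, $H^i_c$ has weights at most $i$ in both theories [D1], [K1]. So in dimension $n$, the $L$-function determines the eigenvalues on $H^{2n}_c$ and those of weight $2n-1$ on $H_c^{2n-1}$. Now apply Poincaré duality.

(C) Restriction from overconvergent $F$-isocrystals on a smooth variety to convergent $F$-isocrystals on a dense open set is fully faithful [K2, Theorem 5.3]. The horizontal sections over the open set form a constant subobject. It follows that they all extend.

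(D) The Newton polygon of an $F$-isocrystal is lowest at the generic point and constant on a dense open set. On that set there is a filtration with isoclinic quotients of increasing slopes. Unit-root objects correspond to $p$-adic representations of the fundamental group [K2, 3.7, 3.12, 4.2].

Assume the hypotheses of Theorem 1, and put $\delta=s_v(L)>0$ and $\nu=s_v(N)$. We may suppose that $n=\dim X\geq2$. Complex conjugation carries an eigenvalue $\lambda$ on $IH^1(\operatorname{Sym}^mL\otimes N)$ to the eigenvalue $q/\lambda$ on $IH^1(\operatorname{Sym}^mL\otimes N^\vee)$. Replacing $N$ by its dual if necessary, we may therefore assume $v(\lambda)\ge1/2$. Then
$$v(\lambda)+(m+2)\delta-\nu>2.\tag{1}$$

Let $\mathcal E$ and $\mathcal N$ be the companions of $L$ and $N$. Choose a finite extension $K$ of $\mathbb Q_p$ over which they are defined, containing $\lambda$ and an element of each generic slope. Enlarge $q$ so that $K$ has residue field $\mathbb F_q$. By (B), there is a nonzero class
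$$\alpha\in H^1_{\rm rig}(X,\operatorname{Sym}^m\mathcal E\otimes\mathcal N)$$
on which Frobenius acts by $\lambda$.

Let $U\subseteq X$ be a small affine open set, and let $A$ be a smooth $p$-adically complete lift of its coordinate ring to $\mathcal O_K$. Give $A_K=A[1/p]$ the Gauss norm, and let $E$ be its fraction field. We will shrink $U$ finitely many times. This preserves norms, and turns any given nonzero element of $A_K$ into a constant times a unit of $A$. The class $\alpha$ remains nonzero in de Rham cohomology over $A_K$. To see this, apply (C) to the extension of $F$-isocrystals that $\alpha$ defines.

Choose invertible étale coordinates $x_1,\dots,x_n$, and the Frobenius lift $F$ with $F(x_i)=x_i^q$. We norm differential forms by means of the basis $dx_i/x_i$. An $F$-isocrystal on $U$ is an $A_K$-module with a connection $\nabla$ and a Frobenius $\varphi$. Put $\nabla_i=\nabla(x_i\,\partial/\partial x_i)$.

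Dwork's operator $\psi=q^{-n}\operatorname{Tr}_F\circ\varphi^{-1}$ acts on the de Rham complex and commutes with $\nabla$. It satisfies
$$\psi\varphi=1,\qquad \psi(\varphi(\omega)\,\eta)=\omega\,\psi(\eta),$$
and on sections it satisfies $\psi\nabla_i=q\nabla_i\psi$.

An isoclinic object of slope $\mu$ has a lattice, which we may assume free, for which
$$|\psi|\le|q|^{-\mu-k}\ \text{ on $k$-forms},\qquad \Bigl|\tbinom{\nabla_i}{k}\Bigr|\le1\ \text{ for all }k\ge0 .\tag{2}$$
Indeed, after a constant twist the object is unit-root. By (D), it has a lattice with a horizontal $\varphi$-invariant basis over the completion of a pro-étale extension of $A$. The operators $x_i^k\partial_i^k/k!$ preserve that ring.

By (D), there is an exact sequence on $U$
$$0\to\mathcal L\to\mathcal E\to\mathcal L^{-1}\to0,$$
with $\mathcal L$ of rank one and slope $-\delta$. Choose a basis $e,e'$ of $\mathcal E$ with $e\wedge e'=1$ and with $e$ generating the lattice of $\mathcal L$. Write
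$$\nabla e=\kappa e,\quad \nabla e'=-\kappa e'+a_0e,\qquad \varphi e=ce,\quad \varphi e'=c^{-1}(e'+g_0e).$$
Put $a=a_0e^2\in\mathcal L^2\otimes\Omega^1$ and $g=g_0e^2\in\mathcal L^2$. Since $\nabla$ is flat and $\varphi$ is horizontal,
$$\nabla a=0,\qquad \varphi(a)=a+\nabla g.\tag{3}$$
The form $a$ defines a foliation of codimension one, which plays the part of the Higgs field. In the ordinary case it is the foliation by level sets of a Serre–Tate parameter. Our aim is to find a first integral for it.

**Lemma 1.** *For $j\neq0$, $\mathcal L^j\otimes E$ has no nonzero horizontal section. The form $a$ is not exact over $E$.*

*Proof.* We may shrink $U$ and work over $A_K$, and we may assume $j>0$. Then $\mathcal L^j\subset\operatorname{Sym}^j\mathcal E$, and the latter has no nonzero horizontal sections by (B) and (C). If $a$ were exact, the connection on $\mathcal E$ would split, and $\operatorname{Sym}^2\mathcal E$ would have such a section. ∎

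Split the slope filtration of $\mathcal N$ as a filtration of modules, and use the lattices of (2) to norm $\mathcal N$. The matrix of $\varphi^{-1}$ is block triangular. After rescaling the lattices by constants, we may assume that its norm is at most $|q|^{-\nu}$. Put $M_j=\mathcal L^{2j-m}\otimes\mathcal N$. Then
$$|\psi|\le|q|^{(2j-m)\delta-\nu-k}\quad\text{on } M_j\otimes\Omega^k.\tag{4}$$

Fix $\rho>0$ with $\rho|g|<|p|^{1/(p-1)}$, such that no positive power of $\rho$ lies in $|K^*|$. Let $W$ be the completion of $\bigoplus_{j\in\mathbb Z}M_j$ for the norm $\max_j|h_j|\rho^j$. It is a module over the Banach algebra $\mathcal R$ obtained in the same way from $\bigoplus_j\mathcal L^{2j}$. One may think of its elements as Laurent series in $e^2$ on a circle of radius $\rho$.

The operator $D=\nabla+a$ is a flat connection on $W$, and it preserves the subspaces $W_{\ge j}$. By (3), $\Phi=\exp(g)\varphi$ is a Frobenius structure on each quotient $W_{\ge i}/W_{>j}$. Likewise, $\Psi=\psi\circ\exp(-g)$ is a bounded endomorphism of the de Rham complex of $W_{\ge0}$, which induces a left inverse of $\Phi$ on these quotients. Sending $e^{2j-m}$ to $\frac{m!}{(m-j)!}\,e'^{\,m-j}e^j$ gives an isomorphism
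$$W_{\ge0}/W_{>m}\cong\operatorname{Sym}^m\mathcal E\otimes\mathcal N,$$
compatible with the connections and with Frobenius.

**Lemma 2.** *The class $\alpha$ lifts to a $D$-closed form $B\in W_{\ge0}\otimes\Omega^1$.*

*Proof.* Since $\Phi\alpha=\lambda\alpha$, we have $\lambda\Psi\alpha=\alpha$. So the obstruction to lifting, which lies in $H^2(W_{>m})$, is killed by $1-\lambda\Psi$. By (1) and (4), $\lambda\Psi$ has norm less than one on $W_{>m}\otimes\Omega^k$ for $k\le2$. Thus $1-\lambda\Psi$ is invertible on $1$-forms and $2$-forms, and its inverse commutes with $D$. It is therefore injective on $H^2(W_{>m})$. ∎

The main point is that $B$ becomes exact once negative powers of $e^2$ are allowed. The method, which detects invertibility by the growth of Taylor coefficients, is in the spirit of Dwork and Robba [DR].

**Proposition.** *After shrinking $U$, every $D$-closed form in $W\otimes\Omega^1$ is $D$-exact.*

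*Proof.* Write $a=\sum a_i\,dx_i/x_i$ and $D_i=\nabla_i+a_i$. The $D_i$ commute. It is enough to show that one of them is bijective on $W$, for then $h=D_i^{-1}B_i$ solves $Dh=B$ for any closed $B=\sum B_i\,dx_i/x_i$.

For $k\ge1$, let $b_k$ be the polynomial $\binom zk/z$. We first claim that the sections $b_k(\nabla_i)a_i$ of $\mathcal L^2$ are unbounded as $i$ and $k$ vary.

Suppose that they are bounded by a constant $c_*$. By (2) and Mahler's theorem, $f(\nabla_i)$ is defined on $\mathcal L^2$ for every continuous $f:\mathbb Z_p\to K$, and its norm is at most $\sup|f|$. If $f$ is a polynomial, expanding $zf(z)$ in binomial coefficients gives
$$|f(\nabla_i)a_i|\le c_*\sup_{z\in\mathbb Z_p}|zf(z)|.$$
By density this holds for all continuous $f$. Take for $f$ the characteristic function of $q^r\mathbb Z_p$. On sections we have $\psi^rf(\nabla_i)=f(q^r\nabla_i)\psi^r=\psi^r$, and $|\psi|\le|q|^{2\delta}$ on $\mathcal L^2$. Therefore
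$$|\psi^ra|=\max_i|q^{-r}\psi^r(a_i)|\le |q|^{-r}\,|q|^{2\delta r}\,c_*|q|^{r}\longrightarrow0 .$$
On the other hand, (3) gives $a=\psi^ra+\nabla(\psi g+\dots+\psi^rg)$, and the series $\sum\psi^rg$ converges. So $a$ is exact, contrary to Lemma 1. This proves the claim.

Now let $D_i$ act on $\mathcal R$ by the same formula, and put $c_k=\binom{D_i}{k}(1)$. This is a finite sum of sections of the $\mathcal L^{2j}$, and its component in $\mathcal L^2$ is $b_k(\nabla_i)a_i$. By the claim, we can choose $i$ so that some $c_k$ has norm greater than one in $\mathcal R$. Take the least such $k$. By the choice of $\rho$, one term of $c_k$ strictly dominates the others. After shrinking $U$, that term is invertible. So $c_k$ is a unit of $\mathcal R$, with $|c_k^{-1}|<1$.

Suppose first that $\mathcal N$ is isoclinic. The Leibniz rule gives the following identity of operators on $W$:
$$\binom{D_i}{k}=c_k+\sum_{r<k}c_r\binom{\nabla_i}{k-r}.$$
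The sum has norm at most one, by (2) and the minimality of $k$. Hence $\binom{D_i}{k}$ is bijective, and so is its factor $D_i$.

In general, the slope filtration of $\mathcal N$ induces a finite $D_i$-stable filtration of $W$. We have just shown that $D_i$ is bijective on each of its quotients. ∎

The polar part of a primitive of $B$ now yields the first integral.

**Lemma 3.** *There is $u\in E$ with $du\ne0$ and $a\wedge du=0$.*

*Proof.* Write $B=Dh$, with $h=\sum h_j\in W$. Since $B$ has no terms of negative index,
$$\nabla h_j=-a\,h_{j-1}\qquad(j<0).\tag{5}$$
In particular, $a\wedge\nabla h_j=0$ for $j<0$.

We claim that $h_j\ne0$ for all $j<0$. Otherwise (5) shows that $h\in W_{\ge-r}$ for some $r\ge1$. Then $\alpha$ lies in the image of the boundary map
$$H^0(W_{\ge-r}/W_{\ge0})\longrightarrow H^1(W_{\ge0}/W_{>m}),$$
which commutes with $\Phi$. So $\lambda$ is an eigenvalue of $\Phi$ on the space on the left. That space embeds in the fiber at a closed point $y$ of $U$. On this fiber, the eigenvalues of Frobenius are products of eigenvalues on $\mathcal E_y$ and $\mathcal N_y$, and so have weight zero. But $\lambda$ has weight one. This proves the claim.

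Use $e$ to regard the $h_j$ as vectors in $\mathcal N\otimes E$. Let $r\ge1$ be maximal such that $h_{-1},\dots,h_{-r}$ are independent. Then
$$h_{-r-1}=\sum_{j=1}^r w_jh_{-j},\qquad w_j\in\mathcal L^{-2(r+1-j)}\otimes E,$$
and the $w_j$ are not all zero. Applying $a\wedge\nabla$ gives $a\wedge\nabla w_j=0$ for every $j$. We thus obtain, for some $k>0$, a nonzero $w\in\mathcal L^{-k}\otimes E$ such that $\nabla w=aw'$ with $w'\in\mathcal L^{-k-2}\otimes E$.

By Lemma 1, $w'\ne0$. Flatness gives $a\wedge\nabla w'=0$. So the function
$$u=w'^{\,k}/w^{k+2}\in E$$
satisfies $a\wedge du=0$. If $du=0$, then $k\,\nabla w'/w'=(k+2)\,\nabla w/w$, and hence $\nabla(w/w')=-(2/k)\,a$. This contradicts Lemma 1. ∎

It remains to reduce $u$ modulo $p$.

*Proof of Theorem 1.* Shrink $U$ so that $u\in A_K$ and one partial derivative of $u$ is a unit of $A_K$. Then $a$ is a multiple of $du$. Subtracting a nearest constant and rescaling, we may assume that $u\in A$ and that its reduction $\bar u$ is not constant.

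Let $C$ be the smooth projective curve whose function field is the algebraic closure of $\mathbb F_q(\bar u)$ in $\mathbb F_q(X)$. Shrink $U$ again, so that the induced map $f:U\to C$ is smooth with geometrically connected fibers.

Let $y$ be a closed point in the image of $\bar u$, and lift it to an integral point $\tilde y$ over a finite extension of $K$. The affinoid $\{u=\tilde y\}$ is smooth, and $a$ restricts to zero on it. By the reduced fiber theorem [BLR], after a further finite extension this affinoid has a formal model whose special fiber $Z$ is geometrically reduced, and finite and surjective over $\bar u^{-1}(y)$. The model is smooth along the smooth locus $Z^\circ$ of $Z$. Since $a$ vanishes there, $ee'$ is a nonzero horizontal section of the pullback of $\operatorname{Sym}^2\mathcal E$ to $Z^\circ$. By (C) and (B), $\operatorname{Sym}^2L$ has a nonzero invariant on each geometric component of $Z^\circ$.

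Every fiber of $f$ over a closed point is dominated by such a component. So the Zariski closure of the geometric monodromy of $L$ on the fiber is a proper subgroup of $SL_2$. It is reductive, because $L$ is pure [D1, 3.4.1]. A proper reductive subgroup of $SL_2$ either normalizes a torus or is binary tetrahedral, octahedral or icosahedral. In each case it fixes a nonzero vector in $\operatorname{Sym}^{12}$.

Now work over $\bar{\mathbb F}_q$. By generic base change [D2, 1.9], the sheaf $f_*\operatorname{Sym}^{12}L$ is lisse and nonzero on a dense open set $C^\circ$, and over this set $f^*f_*\operatorname{Sym}^{12}L$ is a subsheaf of $\operatorname{Sym}^{12}L$. The latter is irreducible, so the two are equal. Thus $L$ has monodromy in $\{\pm1\}$ on the general fiber. After shrinking $C^\circ$, we get $\operatorname{ad}L=f^*V$ for a local system $V$ on $C^\circ$, which has infinite monodromy.

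Finally, we show that $f$ extends to $\bar X$. Let $X'$ be the normalization of the closure of its graph in $\bar X\times C$. Since $X'$ is normal, the isomorphism $\operatorname{ad}L\cong f^*V$ extends over the whole preimage of $C^\circ$ in $X'$. If $X'\to\bar X$ were not an isomorphism, Zariski's main theorem would give a curve in one of its fibers that maps onto $C$. On that curve $\operatorname{ad}L$ is constant, so $V$ would have finite monodromy. Hence $X'=\bar X$, and $L$ comes from a curve. ∎

We turn to Theorem 2. The use of weights to remove higher obstructions is standard; compare Pridham [P]. What is special to rank two is that the bracket $\wedge^2\mathfrak{sl}_2\to\mathfrak{sl}_2$ is an isomorphism.

*Proof of Theorem 2.* We will show that
$$H^1(\bar X,\operatorname{Sym}^mL\otimes\operatorname{Sym}^{m+2}L')\ne0\quad\text{for every }m.\tag{6}$$
Since $s_v(\operatorname{Sym}^{m+2}L')=(m+2)s_v(L')$, Theorem 1 then applies for large $m$. Note that $L$ and $L'$ are not geometrically isomorphic. Otherwise they would differ by a sign character and have the same slopes.

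Put $\pi=\pi_1(\bar X)$. Let $(S,\mathfrak m)$ be the universal deformation ring of $L|_\pi$, as an $SL_2$-representation over Artin local $\Lambda$-algebras. Let $P_S$ be the universal deformation. Frobenius acts on $S$, and $\mathfrak m/\mathfrak m^2$ is dual to $H^1(\bar X,\operatorname{ad}L)$. So $\mathfrak m^j/\mathfrak m^{j+1}$ is pure of weight $-j$.

The tautological class $\xi\in H^1(\bar X,\operatorname{ad}L)\otimes\mathfrak m/\mathfrak m^2$ is Frobenius invariant. Because $P_S$ exists modulo $\mathfrak m^3$, the bracket $[\xi,\xi]$ vanishes in $H^2(\bar X,\operatorname{ad}L)\otimes\mathfrak m^2/\mathfrak m^3$. As $\xi$ has odd degree, $\xi\cup\xi$ takes values in $\wedge^2\operatorname{ad}L$. Hence $\xi\cup\xi$ itself vanishes.

Put
$$V=\operatorname{Sym}^mL\otimes\operatorname{Sym}^{m+2}L,\qquad V_S=\operatorname{Sym}^mL\otimes\operatorname{Sym}^{m+2}P_S.$$
Then $V^\pi=0$, and $V$ has a direct summand $\iota:\operatorname{ad}L\hookrightarrow V$. We lift $\iota\xi$ successively to the weight zero parts of the groups $H^1(\bar X,\mathfrak mV_S/\mathfrak m^{j+1}V_S)$. The obstruction at stage $j$ lies in the weight zero part of $H^2(\bar X,V)\otimes\mathfrak m^j/\mathfrak m^{j+1}$. For $j=2$ it is an image of $\xi\cup\xi$, so it vanishes. For $j\ge3$ that space is pure of weight $2-j\ne0$, so the obstruction vanishes again. In the limit we obtain a cocycle $b:\pi\to\mathfrak mV_S$ lifting $\iota\xi$.

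Choose topological generators $\gamma_1,\dots,\gamma_r$ of $\pi$, and identify a cocycle with its values on them. Since $V^\pi=0$, the coboundaries form a direct summand of $V_S^r$, with free quotient $Q$. The coordinates of the image of $b$ in $Q$ generate $\mathfrak m$. Indeed, modulo $\mathfrak m^2$ this image is $\iota\xi$, and $\iota$ is injective on $H^1$.

Let $R_1$ be the quotient, by a minimal prime, of the completion of $R[1/\ell]$ at $x$. Then $R$ injects into $R_1$, and $P$ defines a map $S\to R_1$. This map does not kill $\mathfrak m$. If it did, $P$ would have constant traces, and $L'$ would be geometrically isomorphic to $L$. So over the fraction field of $R_1$, the cocycle $b$ is not a coboundary.

The cocycles with values in $\operatorname{Sym}^mL\otimes\operatorname{Sym}^{m+2}P$ are the solutions of a system of linear equations with coefficients in $R$. We have shown that over the fraction field of $R$ the solution space has dimension greater than $\dim V$. By semicontinuity the same is true at $x'$, where the coboundaries have dimension at most $\dim V$. This proves (6).

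For the last assertion of the theorem, a local system with finite monodromy has $s_v=0$ for all $v$, while $s_v(L)>0$ for some $v$ by the proof of the first corollary. ∎
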